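\documentclass[11pt,nobibnotes,prl,amsmath]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Proof that the Helium Dianion is Unstable and that an Atom Binds Fewer than $5Z/4+2$ Electrons.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in nonrelativistic quantum mechanics a nucleus of charge $Z\leq 2$ cannot bind four electrons, even at the threshold. The nucleus may have any mass from 5000 electron masses to infinity, so the result covers He$^{2-}$ for both stable isotopes. The proof expresses the screening of the nucleus through a projection on the inner orbit. We also show that a fixed nucleus of any charge $Z$ binds fewer than $5Z/4+2$ electrons. For every element from lithium to oganesson this improves the bounds of Lieb, of Nam, and of Hundertmark, Pattakos and Schulz.
\end{abstract}

\maketitle

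\section{Introduction}

Many atoms bind one extra electron, but no stable atomic dianion has been found in vacuum \cite{dianions}. It is an old conjecture that the Schr\"odinger equation forbids such ions, so that the maximal number $N_c$ of electrons bound by a nucleus of integer charge $Z$ is at most $Z+1$ \cite{survey}. Lieb's inequality $N_c<2Z+1$ \cite{lieb} settles this for hydrogen but already allows He$^{2-}$. Nam \cite{nam} proved $N_c<1.22Z+3Z^{1/3}$, and Hundertmark, Pattakos and Schulz \cite{hps} proved $N_c<1.2072Z+2.96Z^{1/3}$ and $N_c<1.1185Z+3.90Z^{1/3}+0.15$ (for $Z\geq2$ and $Z\geq4$ respectively). These bounds do not improve on Lieb's for $Z\leq5$. A recent preprint \cite{openai} announces $N_c\leq Z+C$ with an unspecified constant. This Letter has two purposes: (i) to exclude He$^{2-}$ with the motion of the nucleus taken into account, and (ii) to lower the explicit bound on $N_c$ for all heavier elements.

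The closest earlier result is that of Liang \cite{liang}, who showed that a fixed helium nucleus does not bind three electrons. It is not known in general that failure to bind $N$ electrons implies failure to bind $N+1$, so his conclusion is $N_c\in\{2,4\}$. Liang also mentions a computer-assisted study of the maximal ionization of helium and lithium \cite{syt}. We have not seen that preprint. It may contain our conclusions for a fixed nucleus with $Z=2$ or $3$, and we claim no priority for those two cases.

The physical reason for the instability of He$^{2-}$ is screening. If two electrons occupy the inner orbit, the other two see a neutral core, and their mutual repulsion drives them away. If the inner orbit has a vacancy, the outer electrons are attracted, but the vacancy costs more energy than they gain. By the Pauli principle there are no other cases. In heavier atoms a second effect is useful: many charges cannot all stay on opposite sides of the nucleus, so their repulsion is larger than the triangle inequality suggests.

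Let $M\leq\infty$ be the mass of the nucleus. In atomic units, with the center of mass removed, the Hamiltonian is
\begin{equation}\label{ham}
H_N=\sum_{i=1}^N\Bigl(\frac{{\bf p}_i^2}{2}-\frac{Z}{r_i}\Bigr)+\sum_{i<j}\frac1{r_{ij}}+\frac1{2M}\Bigl(\sum_{i=1}^N{\bf p}_i\Bigr)^2 ,
\end{equation}
where $r_i=|{\bf r}_i|$ and $r_{ij}=|{\bf r}_i-{\bf r}_j|$. It acts on antisymmetric functions of $N$ particles with spin $1/2$. Let $E_N$ be the bottom of its spectrum. The essential spectrum begins at $E_{N-1}$ \cite{reed}, and $N_c$ is the largest $N$ with $E_N<E_{N-1}$. For real $Z>0$ we shall prove
\begin{gather}
Z\leq2,\quad 5000\leq M\leq\infty\quad\Longrightarrow\quad H_4\text{ has no eigenvalue }E\leq E_3,\label{result1}\\
N\geq\tfrac54Z+2,\quad M=\infty\quad\Longrightarrow\quad E_N=E_{N-1}.\label{result2}
\end{gather}
The nuclei of $^3$He and $^4$He have $M\approx5496$ and $7294$, so Eq.~(\ref{result1}) applies to both. For a fixed helium nucleus the two statements give $N_c\leq3$, as conjectured. Combined with \cite{liang}, which is not used in the proofs, they give $N_c=2$. For $Z=3,\dots,10$ Eq.~(\ref{result2}) gives $N_c\leq5,6,8,9,10,11,13,14$, where Refs.~\cite{lieb,nam,hps} give $6,8,10,12,14,15,17,18$. It gains at least one electron for every $3\leq Z\leq118$.

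Our proof of Eq.~(\ref{result1}) follows the idea by which Gridnev and Greiner \cite{gg}, building on Thirring \cite{thirring}, excluded the hydrogen-antihydrogen molecule. One projects on the tight inner orbit, obtains an effective screened potential, and shows by an inequality of Hardy type that this potential is too weak to bind. Here the threshold is not known explicitly, and we eliminate it by the multiplier method of Benguria and Lieb \cite{lieb}. We bound the repulsion through its inverse, as did Bazley \cite{bazley} and Hill \cite{hill}. The additional step is to let the bound for each pair of electrons depend on how many of the other two are in the inner orbit. All numbers below can be checked with a pocket calculator.

We fix the notation first. Measuring lengths in units of $8/(7Z)$ and energies in units of $7Z^2/16$, we have
\[
H_4=\sum_ih_i+\sum_{i<j}\frac q{r_{ij}}+\frac kM\Bigl(\sum_i{\bf p}_i\Bigr)^2,\qquad h=k{\bf p}^2-\frac2r,\qquad k=\frac78,\qquad q=\frac2Z\geq1 .
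\]
Put $a=7/2$, $\rho=\max(r,a)$ and
\[
W=\frac\rho a,\qquad \omega=\frac{W-1}r=\Bigl(\frac1a-\frac1r\Bigr)_+,\qquad t=\frac17-\frac1{4\rho},\qquad V_{ij}=\frac{W_i+W_j-1}{r_{ij}} .
\]
A subscript $i$ refers to the $i$th electron. The function $t$ is nondecreasing and $W-1/2=2t\rho$, so
\begin{equation}\label{classical}
V_{12}\geq\frac{2(t_1\rho_1+t_2\rho_2)}{\rho_1+\rho_2}\geq t_1+t_2\geq\frac17 .
\end{equation}

Suppose that $H_4\Psi=E\Psi$ with $\|\Psi\|=1$ and $E\leq E_3$, and let $\langle\cdot\rangle$ denote expectation in $\Psi$. We use Hylleraas' variational bound $E_{\rm He}\leq-2.902$ for the energy of helium with a fixed nucleus, in atomic units \cite{hylleraas}. In the helium ground state the kinetic energy is $|E_{\rm He}|$ by the virial theorem, and the repulsion is at most $E_{\rm He}+4<1.1$. Taking this state as a trial function gives
\begin{equation}\label{upper}
E\leq E_2\leq\tfrac47\bigl[(1-2/M)E_{\rm He}+1.1(q-1)\bigr]\leq-1.657+0.63(q-1).
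\end{equation}

The operator $G_i=H_4-E-h_i-\sum_{j\neq i}q/r_{ij}$ commutes with ${\bf p}_i$. At fixed ${\bf p}_i$, shifting the other three momenta by $-{\bf p}_i/(M+3)$ turns it into $H_3-E+k{\bf p}_i^2/(M+3)$. Hence $G_i\geq0$ on functions antisymmetric in the other three electrons. With $c=0.997$, the localization formula for $(W_i-c)^{1/2}$ gives
\[
\re\langle(W_i-c)G_i\rangle\geq-\frac kM\sup\frac{|\nabla W|^2}{4(W-c)}\geq-\frac1{840}.
\]
Moreover $\sum_i\langle G_i\rangle\geq-E-\sum_{i<j}\langle q/r_{ij}\rangle$. Inserting these bounds into $\sum_i\re\langle W_i(H_4-E)\rangle=0$ we find $\sum_i\re\langle W_ih_i\rangle+q\sum_{i<j}\langle V_{ij}\rangle\leq cE+1/210$. Since $\sum V_{ij}\geq6/7>0.63$, Eq.~(\ref{upper}) yields the necessary condition for stability
\begin{equation}\label{main}
\sum_i\re\langle W_ih_i\rangle+\sum_{i<j}\langle V_{ij}\rangle\leq-1.647 .
\end{equation}
No decay of $\Psi$ is needed here. One first uses $\min(W,L)$ in place of $W$ and then lets $L\to\infty$. The terms with $W_i|\nabla_i\Psi|^2$ and $V_{ij}$ converge monotonically. The others converge by domination, because $|\nabla W|\leq1/a$ and $W/r\leq1/r+1/a$. In particular $\int W_i|\nabla_i\Psi|^2<\infty$. Smooth functions of compact support are dense in this weighted form domain, so it suffices to check the inequalities below on them. We shall show that the left side of Eq.~(\ref{main}) is at least $-1.644$.

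The inner orbit is described by $\phi=\pi^{-1/2}e^{-r}$. Let $P$ project on $\phi$ in the spatial variable, let $Q=1-P$, and let a bar denote the average with respect to $\phi^2$. The mean distance from a point to this orbit is
\[
\kappa(r)=r+\frac1r-\Bigl(\frac1r+\frac12\Bigr)e^{-2r},\qquad\overline\kappa=\frac{35}{16},\qquad\overline{\kappa^2}-\overline\kappa^{\,2}=\frac{2821}{6912}.
\]
We write $V_{12}=1/r_{12}+(\omega_1r_1+\omega_2r_2)/r_{12}$ and bound the two parts separately. Put $\nu=0.36$, $\sigma=0.448$, $U=1/(\kappa+\nu)$ and $B=U-P/(\overline\kappa+\nu)$. The first bound, a variant of Hill's, is
\begin{equation}\label{hill}
1/r_{12}\geq\sigma P_1P_2+B_1P_2+P_1B_2 .
\end{equation}

To prove it, consider the operator $D$ with kernel $\phi(r_1)r_{12}\phi(r_2)$. Its squared Hilbert-Schmidt norm is $6$. The angular mean of $r_{12}$ is $r_>+r_<^2/(3r_>)$, from which one finds that radial functions contribute $45/8$. Eigenvalues with angular momentum $l\geq1$ are at least threefold degenerate, so their modulus is at most $8^{-1/2}<\nu$. On radial functions
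\[
\|QDQ\|^2\leq\tfrac{45}8-2\overline{\kappa^2}+\overline\kappa^{\,2}=\tfrac{163}{6912}<0.154^2 .
\]
Let $f\perp(\kappa+\nu)\phi$ and $f_0=\langle\phi|f\rangle$. Then $(\overline\kappa+\nu)f_0=-\langle Q\kappa\phi|Qf\rangle$, so $|f_0|^2\leq0.063\|Qf\|^2$. Also $\langle f|Df\rangle=\langle Qf|DQf\rangle-(\overline\kappa+2\nu)|f_0|^2$. Treating $l=0$ and $l\geq1$ separately we obtain
\begin{equation}\label{exchange}
\nu\|f\|^2+\langle f|Df\rangle\geq0,\qquad\nu\|f\|^2-\langle f|Df\rangle\geq6.5|f_0|^2 .
\end{equation}
Now apply the right side of Eq.~(\ref{hill}) to a function $\psi$ and write the result as $\Xi=s\,\phi\otimes\phi+f\otimes\phi+\phi\otimes g$. We have $B(\kappa+\nu)\phi=0$ and $B(\kappa+\nu)B=B$. Therefore $f,g\perp(\kappa+\nu)\phi$ and
\[
\langle\Xi|\psi\rangle=|s|^2/\sigma+\langle f|(\kappa+\nu)f\rangle+\langle g|(\kappa+\nu)g\rangle .
\]
With $f_\pm=(f\pm g)/\sqrt2$ this gives
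\[
\langle\Xi|\psi\rangle-\langle\Xi|r_{12}\Xi\rangle=(\sigma^{-1}-\overline\kappa)|s|^2+2\sqrt2\,\nu\re\bigl(s^*\langle\phi|f_+\rangle\bigr)+\sum_\pm\bigl(\nu\|f_\pm\|^2\mp\langle f_\pm|Df_\pm\rangle\bigr).
\]
This is nonnegative by Eq.~(\ref{exchange}), because $\sigma^{-1}-\overline\kappa>0.044$ and $0.044\cdot6.5>2\nu^2$. Hence $\langle\psi|r_{12}^{-1}\psi\rangle\geq2\langle\Xi|\psi\rangle-\langle\Xi|r_{12}\Xi\rangle\geq\langle\Xi|\psi\rangle$, which is Eq.~(\ref{hill}).

The second bound keeps both the screening by the inner orbit and most of the repulsion between outer electrons. With $\theta=7/16$ it reads
\begin{equation}\label{screen}
\frac{\omega_1r_1+\omega_2r_2}{r_{12}}\geq\theta(\omega_1+\omega_2)+Y_1P_2+P_1Y_2,\qquad Y=\frac{9\,\omega/16}{1.013+8.4/r^2}.
\end{equation}
The left side minus $\theta(\omega_1+\omega_2)$ equals $S_{12}+S_{21}$, where
\[
S_{12}=\omega_1\Bigl(\frac{r_1}{r_{12}}-\theta\Bigr)+\theta\min(\omega_1,\omega_2)\frac{r_2-r_1}{r_1+r_2}.
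\]
It is enough to show $S_{12}\geq Y_1P_2$ at fixed ${\bf r}_1$. For $r_1\leq a$ both sides vanish. For $r_1>a$ put $s=r_{12}/r_1$ and $\epsilon=a\omega_2$. Monotonicity of $\omega$ gives $S_{12}/\omega_1\geq1/s-2\theta r_1/(r_1+r_2)\geq(1-2\theta)/s$. The last term of $S_{12}$ is negative only for $a<r_2<r_1$, and there $\omega_2/\omega_1\leq\epsilon r_1/(r_1-r_2)$. Thus also $S_{12}/\omega_1\geq(1-\theta s-\theta\epsilon)/s$. With $\tau=s+\epsilon$ it follows that
\[
0<\frac{\omega_1}{S_{12}}\leq\frac\tau{\max(1-\theta\tau,1-2\theta)}\leq\frac{16}9\Bigl[1+\frac{16}9(\tau-1)+\frac{56}9(\tau-1)^2\Bigr].
\]
The parabola is tangent to the middle expression at $\tau=1$ and meets it again at $\tau=2$. We average over ${\bf r}_2$. With $\iota=(1+r_1/2)e^{-2r_1}<0.0026$,
\[
\overline{s-1}=\frac{1-\iota}{r_1^2},\quad\overline{(s-1)^2}=\frac{1+2\iota}{r_1^2},\quad\overline\epsilon=\frac92e^{-7},\quad\overline{\epsilon^2}=e^{-7},\quad\overline{(s-1)\epsilon}\leq\frac{\overline{r_2^2\epsilon}}{3r_1^2}=\frac{787e^{-7}}{24r_1^2}.
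\]
So the average of the square bracket is at most $1.013+8.4/r_1^2$, that is, $\overline{1/S_{12}}\leq1/Y_1$. The Schwarz inequality $|\langle\phi|\psi\rangle|^2\leq\overline{1/S_{12}}\,\langle\psi|S_{12}\psi\rangle$ completes the proof of Eq.~(\ref{screen}).

We return to four electrons. The operator $V_{ij}$ commutes with the projections $P$ of the other two electrons. On the subspace where both of these equal $1$ we bound $V_{ij}$ by Eq.~(\ref{classical}). On its complement we use the sum of Eqs.~(\ref{hill}) and (\ref{screen}). The terms acting on electron $i$ then depend only on $n_i=\sum_{j\neq i}P_j$. For $n_i=n\leq2$ they add up to $A_n-nP/(\overline\kappa+\nu)$, where
\[
A_0=\re(Wh)+3\theta\omega,\qquad A_1=A_0+U+Y,\qquad A_2=\re(Wh)+2(\theta\omega+U+Y)+t .
\]
We shall prove the one-body inequalities $A_n\geq\beta_n-\mu_nP$ with
\begin{equation}\label{onebody}
(\beta_0,\mu_0)=(-0.411,\,0.804),\qquad(\beta_1,\mu_1)=(-0.142,\,0.594),\qquad(\beta_2,\mu_2)=(0.094,\,1).
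\end{equation}
They bound the left side of Eq.~(\ref{main}) from below by the expectation of a function of $\sum_iP_i$. By the Pauli principle this sum equals $0$, $1$ or $2$. The corresponding values of the function are
\begin{gather*}
4\beta_0=-1.644,\qquad\beta_0-\mu_0+3\beta_1=-1.641,\\
2\bigl(\beta_1-\mu_1-(\overline\kappa+\nu)^{-1}\bigr)+\sigma+2\beta_2>-1.622 .
\end{gather*}
All three exceed $-1.647$, in contradiction with Eq.~(\ref{main}). Thus Eq.~(\ref{result1}) is reduced to Eq.~(\ref{onebody}).

Take a function with angular momentum $l$ and real reduced radial part $u(r)$. The radial part of $\phi$ is $u_0=2re^{-r}$. Put $v=u(a)$, $\xi=\int_0^au_0u\,dr$ and $\xi'=\int_a^\infty u_0u\,dr$. The quadratic form of $A_n-\beta_n$ is
\begin{equation}\label{radial}
\int_0^\infty\Bigl[kWu'^2+\Bigl(\frac{kl(l+1)W}{r^2}+\Phi_n-\beta_n\Bigr)u^2\Bigr]dr-\frac{v^2}8 .
\end{equation}
For $r<a$ the potentials are $\Phi_0=-2/r$, $\Phi_1=U-2/r$ and $\Phi_2=2U-2/r+1/14$. For $r>a$, with $\Lambda=1/r-U+9\omega/16-Y$,
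\[
\Phi_0=-\frac{11}{56}-\frac{21}{16r},\qquad\Phi_1=-\frac1{28}-\frac7{8r}-\Lambda,\qquad\Phi_2=\frac17-\frac1{4r}-2\Lambda .
\]

We treat the region $r>a$ first. From $\kappa\leq r+1/r$ and $1-(1.013+8.4/r^2)^{-1}\leq0.013+8.2/(r^2+8)$ we get
\[
r\Lambda\leq0.0021r-0.007+\frac{0.36r+1}{r^2+0.36r+1}+\frac{1.32(r-a)}{r^2+8}\leq0.0021r+0.155 .
\]
Indeed, with denominators cleared and $s=r-4.5\geq-1$, the last step says that $0.461155-0.1131s+(2.39312+1.29432s+0.162s^2)s^2\geq0$, and the bracket exceeds $1$. So for $l=0$ the exterior part of Eq.~(\ref{radial}), including the last term, is at least
\[
O[u]=\frac14\int_a^\infty\bigl[ru'^2+(\lambda-\gamma/r)u^2\bigr]dr-\frac{v^2}8,
\]
with $\lambda,\gamma$ from Table~\ref{outer}. For $l\geq1$ the same holds with $\gamma-2$ in place of $\gamma$.

\begin{table}[ht]
\caption{Data for $r>a$. The values of $\lambda,\gamma,b,C,r_c$ are exact and $c_0,c_1,c_2$ are rounded. The error in $y$ is below $3\cdot10^{-4}$. The last row is used for $n=1$, $l\geq1$.}\label{outer}
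\begin{ruledtabular}
\begin{tabular}{cccccccccccc}
$n$&$\lambda$&$\gamma$&$b$&$C$&$r_c$&$c_0$&$c_1$&$c_2$&$x\geq$&$y$&$z\leq$\\ \hline
0&0.858&5.25&1.57&0.225&3.5&0.029&0.033&0.631&$-0.1315$&0.2455&0.038\\
1&0.416&4.12&2.2&0.135&5&0.072&$-0.194$&0.318&$-0.4300$&0.3125&0.059\\
2&0.178&2.24&2&0.08&6&0.230&0.122&0.156&$-0.3884$&0.3165&0.061\\
 &0.416&2.12&1&0.12&3.5&0.789&0.908&0.399&$-0.1200$& &
\end{tabular}
\end{ruledtabular}
\end{table}

Suppose that $f>0$, $f(a)=1$, and that $X=rf'/f$ is continuous and satisfies
\begin{equation}\label{riccati}
rX'+X^2\leq\lambda r-\gamma .
\end{equation}
Integration by parts gives the inequality of Hardy type $O[u]\geq xv^2+\frac14\int_a^\infty rf^2[(u/f)']^2dr$, where $x=-X(a)/4-1/8$. Put $J(r)=f(r)^{-1}\int_r^\infty u_0f$, $y=J(a)$ and $z=4\int_a^\infty J^2dr/r$. Then $\xi'-yv=\int_a^\infty Jf(u/f)'dr$, and by the Schwarz inequality
\begin{equation}\label{out}
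O[u]\geq xv^2+(\xi'-yv)^2/z .
\end{equation}

On $[a,12]$ we take $f\propto(1-b/r)e^{-Cr}$, so that $X=b/(r-b)-Cr$. With $s=r-r_c$, Eq.~(\ref{riccati}) becomes
\[
(r-b)\bigl[(\lambda+C)r-C^2r^2-\gamma\bigr]+b(1+2Cr)\equiv c_0+c_1s+(c_2-C^2s)s^2\geq0 .
\]
In the rows with $r_c=a$ all three terms are nonnegative on this interval. In the other two rows $c_1^2<4c_0(c_2-C^2s)$. Beyond a point $R$ we can continue with $X={\rm const}-\sqrt{\lambda r}$. Substitution shows that this satisfies Eq.~(\ref{riccati}) for all $r\geq R$ provided
\begin{equation}\label{continue}
X(R)^2+\gamma\leq\lambda R+\tfrac12\sqrt{\lambda R}.
\end{equation}
At $R=12$ the four rows give $11.75<11.90$, $6.07<6.10$, $2.82<2.86$ and $3.95<6.10$.

If the first formula for $f$ held for all $r$, then $J$ would be
\[
J_*=\frac{u_0}{1+C}+\frac{u_0}{(1+C)^2(r-b)}\leq2e^{-r}\Bigl(\frac r{1+C}+b'\Bigr),\qquad b'=\frac a{(a-b)(1+C)^2},
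\]
and $z$ would be at most $8e^{-7}[4/(1+C)^2+2b'/(1+C)+b'^2/a]$. In the first three rows both versions of $f$ decrease for $r>12$, and $f\geq f(12)$ on $[a,12]$. Hence $|J-J_*|\leq\int_{\max(r,12)}^\infty u_0$, which changes $y$ and $z$ by less than $2\cdot10^{-4}$. This gives the last columns of Table~\ref{outer}.

In the region $r<a$ we use
\begin{equation}\label{minorant}
U\geq\frac{r+3}{1.25r^2+1.86r+5.58}\geq0.017r^2-0.172r+0.637-\frac{0.023}r\equiv U_* .
\end{equation}
The first inequality is equivalent to $(12-14r+6r^2-r^3)e^{2r}\leq12+10r+2r^2$. The $j$th Taylor coefficient of the left side is $-2^{j-3}(j-6)(j^2-9j+16)/j!$, which agrees with the right side for $j\leq2$ and is nonpositive for $j\geq3$. In the second inequality we multiply the difference by $r(1.25r^2+1.86r+5.58)$ and subtract $0.02125(a-r)(r^2-2.565r+1.173)^2$. On $[0,a]$ the remainder is at least $0.0119r^2-0.0349r+0.026>0$. The middle expression in Eq.~(\ref{minorant}) decreases and exceeds $0.237$ at $r=a$. Therefore $\Phi_2-\beta_2\geq\Phi_1-\beta_1$ for $r<a$, and the interior bounds for $n=1$ also hold for $n=2$.

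For $l=0$ and $n=0,1$ the interior part of Eq.~(\ref{radial}) is at least $I[u]=\int_0^a(ku'^2+Fu^2)dr$, where $F=nU_*-2/r-\beta_n$. The equation $-ku''+Fu=-\varsigma u_0$ has the solution $u_0\sum_{j\geq0}d_j(r/a)^j$ with $d_0=1$ and
\begin{equation}\label{recursion}
j(j+1)d_j=14\varsigma\delta_{j2}+
\begin{cases}
(7j-8)d_{j-1}-6.496d_{j-2},&n=0,\\
(7j-8.092)d_{j-1}-1.344d_{j-2}-8.428d_{j-3}+2.9155d_{j-4},&n=1.
\end{cases}
\end{equation}
Call this solution $g$ for $\varsigma=0$ and $\tilde g$ for $\varsigma=1/2$. The moments $m_j=\int_0^au_0^2(r/a)^jdr$ obey $m_0=1-32.5e^{-7}$ and $m_j=(j+2)m_{j-1}/7-24.5e^{-7}$. Table~\ref{inner} lists the first terms. Four more steps show that $|d_j|\leq10^{-4}\,2^{15-j}$ for $15\leq j\leq18$. This bound extends to all larger $j$ by induction, because $14j+106\leq j(j+1)$ for $j\geq19$. It gives the errors of the sums stated in the table.

\begin{table}[ht]
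\caption{Solutions of Eq.~(\ref{recursion}) and the moments, to within $10^{-5}$. The last three rows are the infinite sums, with errors below $4\cdot10^{-4}$, $5\cdot10^{-3}$ and $2\cdot10^{-4}$ respectively.}\label{inner}
\begin{ruledtabular}
\begin{tabular}{crrrrr}
$j$&$g$, $n=0$&$\tilde g$, $n=0$&$g$, $n=1$&$\tilde g$, $n=1$&$m_j$\\ \hline
0&1.00000&1.00000&1.00000&1.00000&0.97036\\
1&$-0.50000$&$-0.50000$&$-0.54600$&$-0.54600$&0.39353\\
2&$-1.58267$&$-0.41600$&$-0.76163$&0.40504&0.20253\\
3&$-1.44389$&$-0.18000$&$-1.46044$&$-0.20549$&0.12233\\
4&$-0.92984$&$-0.04488$&$-1.02668$&0.14409&0.08251\\
5&$-0.52420$&$-0.00142$&$-0.69453$&$-0.02840$&0.06017\\
6&$-0.28054$&0.00579&$-0.28767$&0.04181&0.04642\\
7&$-0.14459$&0.00441&$-0.11500$&$-0.00116$&0.03734\\
8&$-0.07108$&0.00241&$-0.03142$&0.00761&0.03101\\
9&$-0.03300$&0.00116&$-0.01301$&$-0.00018$&0.02639\\
10&$-0.01440$&0.00051&$-0.00575$&0.00100&0.02289\\
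11&$-0.00591$&0.00021&$-0.00340$&0.00001&0.02017\\
12&$-0.00228$&0.00008&$-0.00149$&0.00015&0.01800\\
13&$-0.00083$&0.00003&$-0.00060$&0.00002&0.01624\\
14&$-0.00028$&0.00001&$-0.00019$&0.00002&0.01478\\ \hline
$\sum d_j$&$-4.5336$&$-0.1277$&$-3.9479$&0.8185&\\
$\sum jd_j$&$-18.151$&$-1.954$&$-17.054$&0.397&\\
$\sum m_jd_j$&0.1462&0.6641&0.2769&0.8247&
\end{tabular}
\end{ruledtabular}
\end{table}

Define
\[
x'=-\frac{kg'(a)}{g(a)},\qquad y'=-\frac1{g(a)}\int_0^au_0g\,dr,\qquad\ell(u)=\xi+y'v,\qquad m=2\ell(\tilde g).
\]
Since $u_0(a)=7e^{-7/2}$ and $x'=5/8-\sum jd_j/(4\sum d_j)$, Table~\ref{inner} gives
\begin{align*}
n=0:&\qquad x'\leq-0.3755,\qquad0.1523\leq y'\leq0.1528,\qquad m\geq1.319,\\
n=1:&\qquad x'\leq-0.4545,\qquad0.3315\leq y'\leq0.3321,\qquad m\geq1.763 .
\end{align*}
The table and the tail bound also show that $g/u_0$ decreases strictly on $[0,a]$ from $1$ to a negative value. So $g$ is a zero mode of the form $I[u]+x'v^2$ with exactly one node, and by Sturm's theorem this form has exactly one negative eigenvalue. By Green's identity the associated bilinear form takes the value $-\ell(u)/2$ on the pair $(\tilde g,u)$. The form is therefore negative on $\tilde g$. It must then be nonnegative on the subspace $\ell(u)=0$, which is orthogonal to $\tilde g$ with respect to it. Writing $u$ as a multiple of $\tilde g$ plus an element of this subspace, we obtain
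\begin{equation}\label{in}
I[u]\geq-x'v^2-(\xi+y'v)^2/m .
\end{equation}

We add Eqs.~(\ref{out}) and (\ref{in}) and the contribution $\mu_n(\xi+\xi')^2$ of $\mu_nP$. Note that $\xi+y'v=(\xi+\xi')-(\xi'-yv)+(y'-y)v$. By the Schwarz inequality the sum is nonnegative if $x>x'$ and
\[
\frac1{\mu_n}+z+\frac{(y-y')^2}{x-x'}\leq m .
\]
For $n=0,1,2$ the condition $x>x'$ holds, and the second condition follows from
\[
1.2438+0.038+0.0359<1.319,\qquad1.6836+0.059+0.0164<1.763,\qquad1+0.061+0.004<1.763 .
\]
This proves Eq.~(\ref{onebody}) for $l=0$.

For $l\geq1$ the projection $P$ vanishes. Expanding $k\int_0^a[u'-(2/r-4/7+\eta r)u]^2dr\geq0$ shows that the interior part of Eq.~(\ref{radial}) is at least $ka\eta v^2$, provided
\[
\Phi_n+2/r-\beta_n\geq k\bigl[5\eta+(4/7-\eta r)^2\bigr]\qquad(r<a).
\]
For $n=0$ this holds with $\eta=0$. Outside we use Eq.~(\ref{continue}) with $R=a$, $X(a)=-1/2$ and $\gamma=3.25$, which gives $x=0$. For $n=1,2$ we take $\eta=1/24$. On $[0,2]$, $[2,3]$ and $[3,a]$ the left side exceeds $0.491$, $0.409$ and $0.379$ by Eq.~(\ref{minorant}), while the right side is below $0.469$, $0.391$ and $0.357$. So the interior part is at least $v^2/8$. The exterior part is at least $-v^2/8$, by the last row of Table~\ref{outer} for $n=1$, and because $0.178-0.24/r>0$ for $n=2$. This completes the proof of Eq.~(\ref{onebody}) and hence of Eq.~(\ref{result1}).

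We turn to Eq.~(\ref{result2}) and go back to atomic units. Let $N\geq5Z/4+2$. The case $N=3$ follows from Lieb's inequality $N_c<2Z+1$, and the case $N=4$ from Eq.~(\ref{result1}). Suppose then that $N\geq5$ and $E_N<E_{N-1}$. There is a ground state, and it decays exponentially \cite{reed}. Following Nam \cite{nam} we use the multiplier $r_i^2$ and drop the nonnegative term containing $H_{N-1}-E_N$. With $K=\re(r^2{\bf p}^2/2)$ this gives
\begin{equation}\label{namineq}
\sum_i\langle K_i-Zr_i\rangle+\sum_{i<j}\Bigl\langle\frac{r_i^2+r_j^2}{r_{ij}}\Bigr\rangle\leq0 .
\end{equation}

For any distinct nonzero points we claim that
\begin{equation}\label{geometric}
\sum_{i<j}\frac{r_i^2+r_j^2}{r_{ij}}\geq(0.8118N-1.6147)\sum_ir_i .
\end{equation}
We use a positive definite minorant, as Yudin \cite{yudin} did for charges on a sphere. A related positivity of the nonradial part of this kernel is proved in \cite{hps}. For $-1\leq w<1$,
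\[
(1-w)^{-1/2}\geq0.989+0.512w+0.482w^2+0.302w^3 .
\]
Indeed, the left side has a positive fourth derivative, so it lies above the cubic tangent to it at $w=-9/16$ and $w=9/25$. The coefficients of that cubic are $0.98911$, $0.51194$, $0.48226$, $0.30194$ to within $10^{-5}$, so it lies above the right side.

For a pair of points let $s=(r_1^2+r_2^2)^{1/2}$ and $\tau=2r_1r_2/s^2$, and let $\zeta$ be the cosine of the angle between them. Then $(r_1^2+r_2^2)/r_{12}=s(1-\tau\zeta)^{-1/2}$, which is at least
\[
s\bigl(0.989+\tfrac13\,0.482\tau^2\bigr)+s\bigl[0.512\tau\zeta+0.482\tau^2(\zeta^2-\tfrac13)+0.302\tau^3\zeta^3\bigr].
\]
We have $r_1+r_2=s\sqrt{1+\tau}\leq s(2.9044+\tau)/2.76$. The first term is therefore at least $0.8118(r_1+r_2)$, since the resulting quadratic in $\tau$ has a negative discriminant. The second term is a positive semidefinite kernel. This is true of $\zeta$, $\zeta^2-1/3$ and $\zeta^3$ by the addition theorem for spherical harmonics. It is true of $s\tau^j=(2r_1r_2)^j(r_1^2+r_2^2)^{1/2-j}$ for $j\geq1$ because the last factor is a positive superposition of the kernels $e^{-\alpha r_1^2}e^{-\alpha r_2^2}$. Products of such kernels are again positive semidefinite. The sum of the second term over $i<j$ is thus at least minus one half of its diagonal sum, hence at least $-0.8029\sum r_i$. This proves Eq.~(\ref{geometric}).

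Put $\varepsilon=0.8118N-1.6147-Z$. From $Z\leq0.8(N-2)$ we get $\varepsilon\geq0.0118(N-2)>Z/68$. Eqs.~(\ref{namineq}) and (\ref{geometric}) give $\sum_i\langle K_i+\varepsilon r_i\rangle\leq0$. Next, if $P_0$ projects on the hydrogenic ground state, then ${\bf p}^2/2-Z/r\geq-Z^2(1+3P_0)/8$, as in \cite{gg,thirring}. By the Pauli principle the sum of these operators over the electrons is at least $-Z^2(N+6)/8$, and so is $E_N$. The kinetic energy equals $-E_N$ by the virial theorem, and therefore $\sum_i\langle1/r_i\rangle\leq Z(N+6)/4$. It follows that
\begin{equation}\label{last}
\sum_i\Bigl\langle K_i+\varepsilon r_i+\frac{0.0064}{\varepsilon r_i}\Bigr\rangle\leq0.11(N+6).
\end{equation}
In the variable $\chi=\ln(\varepsilon r/0.08)$ the one-body operator in Eq.~(\ref{last}) is unitarily equivalent to
\[
-\frac12\frac{d^2}{d\chi^2}-\frac38+\frac{l(l+1)}2+0.16\cosh\chi .
\]
Since $\cosh\chi\geq1+\chi^2/2$, its eigenvalues are at least $-0.015+0.4j+l(l+1)/2$ with $j=0,1,\dots$. At most two electrons occupy each of the levels $-0.015$ and $0.385$, and all other levels are at least $0.785$. The left side of Eq.~(\ref{last}) is therefore at least $0.785N-2.4$. This exceeds $0.11(N+6)$ for $N\geq5$, and the contradiction proves Eq.~(\ref{result2}).

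The constants in both results were chosen to keep the calculations short and are not optimal. For $Z\geq3$ Eq.~(\ref{result2}) does not reach the conjectured $Z+1$, although it gives $N_c\leq Z+2$ for lithium and beryllium. It is also not meant for the limit $Z\to\infty$, where the bounds of \cite{nam,hps,openai} are stronger.

\begin{thebibliography}{99}

\bibitem{dianions}
M.K. Scheller, R.N. Compton and L.S. Cederbaum, Science {\bf 270}, 1160 (1995)

\bibitem{survey}
P.T. Nam, {\em The ionization problem in quantum mechanics}, arXiv:2206.15393

\bibitem{lieb}
E.H. Lieb, Phys.~Rev.~A {\bf 29}, 3018 (1984)

\bibitem{nam}
P.T. Nam, Commun.~Math.~Phys. {\bf 312}, 427 (2012)

\bibitem{hps}
D. Hundertmark, N. Pattakos and M.R. Schulz, {\em On the excess charge problem of atoms}, arXiv:2504.18487

\bibitem{openai}
OpenAI, {\em Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint (2026), github.com/openai/math

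\bibitem{liang}
H. Liang, {\em Absence of binding for the helium anion}, arXiv:2611.19370

\bibitem{syt}
Shelley, Yang and Tartakovsky, preprint (2026), as cited in \cite{liang}

\bibitem{reed}
M. Reed and B. Simon, {\em Methods of Modern Mathematical Physics}, vol.~4 (Academic Press, New York 1978)

\bibitem{gg}
D.K. Gridnev and C. Greiner, Phys.~Rev.~Lett. {\bf 94}, 223402 (2005)

\bibitem{thirring}
W. Thirring, {\em Lehrbuch der Mathematischen Physik}, vol.~3 (Springer, Wien 1994)

\bibitem{bazley}
N.W. Bazley, Proc.~Natl.~Acad.~Sci.~USA {\bf 45}, 850 (1959)

\bibitem{hill}
R.N. Hill, Phys.~Rev.~Lett. {\bf 38}, 643 (1977)

\bibitem{hylleraas}
E.A. Hylleraas, Z.~Phys. {\bf 54}, 347 (1929)

\bibitem{yudin}
V.A. Yudin, Discrete Math.~Appl. {\bf 3}, 75 (1993)

\end{thebibliography}
\end{document}
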